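\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\Tr}{\mathcal T}
\newcommand{\inc}{\mathrel{\#}}
\DeclareMathOperator{\St}{Star}
\DeclareMathOperator{\supp}{supp}

\title{Computing barycentres in $\ell^p$ cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Prompted by the problem of averaging phylogenetic trees, we study the minimisation of convex functions of distances in CAT(0) cube complexes with an $\ell^p$ metric. We realise each such complex as a subset of an explicit normed space, and prove that the resulting convex relaxation is exact on the star of every vertex. It follows that barycentres can be computed in time polynomial in the number of hyperplanes, the size of the data, and the number of digits required. In particular, this holds for the Fr\'echet mean in Billera--Holmes--Vogtmann tree space, which we obtain from a single second-order cone program.
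\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Nonpositive curvature makes it possible to take averages. Given points $y_1,\dots,y_m$ of a complete CAT(0) space and positive weights $\lambda_i$ summing to $1$, there is a unique point that minimises
\[
x\,\longmapsto\,\sum_{i=1}^m\lambda_i\,d(x,y_i)^2 ,
\]
called the \emph{barycentre} or \emph{Fr\'echet mean}. This is one of the attractions of the space of phylogenetic trees of Billera, Holmes, and Vogtmann \cite{BHV}, and of other configuration spaces that are CAT(0) cube complexes. These spaces are described succinctly, in the sense that a complex with $n$ hyperplanes may have exponentially many maximal cubes. Geodesics can nevertheless be found in polynomial time, by work of Owen--Provan in tree space \cite{OP} and of Hayashi in general \cite{Hay}. The corresponding problem for barycentres has remained open even in tree space, where the lack of a polynomial algorithm is recorded in \cite{Anaya}.

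In this article, we give such an algorithm. It works in every finite CAT(0) cube complex, for every $\ell^p$ metric with rational $p\in(1,\infty)$, and it applies equally to medians and circumcentres.

To our knowledge, earlier methods are of two kinds. Those of the first kind repeatedly move along geodesics towards the data points, as in Sturm's law of large numbers \cite{Stu} and the algorithms of Ba\v c\'ak \cite{Bac} and Miller--Owen--Provan \cite{MOP}. They converge, but the available error bounds decay only like a power of the number of steps. Those of the second kind use Euclidean optimisation inside one cell at a time \cite{MOP,SPM,GLLN}, which leaves the difficulty of finding the right cell. We avoid both difficulties by optimising over a Euclidean box that contains exponentially many cells at once.

Our starting point is the study of $\ell^p$ metrics on cell complexes by Haettel, Hoda, and Petyt \cite{HHP}. Extending the description of CAT(0) geodesics in \cite{OP,AOS}, they show that the $\ell^p$ distance between points of two cubes meeting at a vertex is governed by a decomposition of the two cubes into matched factors, and that this decomposition depends only on the $p^{\rm th}$ powers of the coordinates. Our main construction resembles this decomposition, but applies to a vector that is \emph{not} a point of the complex, matching the vector against itself. Cancelling matched factors then produces a point of the complex, without increasing the distance to any other point. The Busemann-convexity theorem of \cite{HHP} lets us pass from this local statement to a global algorithm.

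\subsection{Tree space}

A phylogenetic tree is a vector of nonnegative edge lengths, indexed by the splits of its set of leaves, whose support consists of pairwise compatible splits. See Section~\ref{sec:trees} for details.

\begin{mthm}[Theorem~\ref{thm:tree_mean}]\label{m:tree}
Given finitely many phylogenetic trees with rational edge lengths, rational weights, and a rational $\eps>0$, one can compute a tree at distance at most $\eps$ from their Fr\'echet mean, in time polynomial in the size of the data and in $\log\frac1\eps$.
\end{mthm}

Behind this is an explicit description of the mean. Rescale the trees $y_1,\dots,y_m$ so that their edges have length at most $1$, and let $V$ be the set of splits that occur in at least one of them. Write $t_+=\max(t,0)$.

\begin{mthm}[Theorem~\ref{thm:socp}]\label{m:socp}
Consider the convex problem of minimising
\begin{equation}\label{eq:socp}
\sum_{i=1}^m\lambda_i\sum_{a\in V}\left(\frac{(x_a-y_{ia})_+^2}{\sigma_{ia}}+\frac{(y_{ia}-x_a)_+^2}{\tau_{ia}}\right)
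\end{equation}
over $x_a,\sigma_{ia},\tau_{ia}\in[0,1]$, subject to $\sigma_{ia}+\tau_{ib}\le1$ whenever $a$ and $b$ are incompatible. Among the vectors $x$ that appear in optimal solutions there is a coordinatewise least one, and it is the Fr\'echet mean of the $y_i$.
\end{mthm}

Note that nothing in \eqref{eq:socp} requires $x$ to be a tree. Theorem~\ref{m:tree} identifies all edges of the mean apart from extremely short ones. We show in Proposition~\ref{pro:sqrt} that deciding exactly which edges are present is at least as hard as the sum-of-square-roots problem, for which no polynomial algorithm is known.

\subsection{CAT(0) cube complexes}

Following Ardila--Owen--Sullivant \cite{AOS}, we specify a finite CAT(0) cube complex $X$ by its set $P$ of hyperplanes and their pairwise relations. This presents $X$ as a subset of $[0,1]^P$. We write $d_p$ for the length metric obtained by giving each cube the $\ell^p$ norm, so that $d_2$ is the CAT(0) metric.

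\begin{mthm}[Theorem~\ref{thm:global} and Corollary~\ref{cor:barycentre}]\label{m:global}
Fix a rational $p\in(1,\infty)$. Let $\Phi:\R^m\to\R$ be convex, nondecreasing in each variable, $L$--Lipschitz, and computable in polynomial time. Given a finite CAT(0) cube complex $X$ and rational points $y_1,\dots,y_m\in X$, one can find a point of $X$ that minimises
\[
\Phi\big(d_p(x,y_1),\dots,d_p(x,y_m)\big)
\]
up to an error $\eps$, in time polynomial in the number of hyperplanes, the size of the data, $\log L$, and $\log\frac1\eps$. For $p=2$, barycentres can be located to within distance $\eps$ in polynomial time.
\end{mthm}

The proof rests on two geometric statements. The first is a global version of the local distance formula of \cite{HHP}.

\begin{mthm}[Distance formula, Theorem~\ref{thm:distance} and Lemma~\ref{lem:evaluate}]\label{m:distance}
For $p\in(1,\infty)$, there is an explicit norm $N_p$ on $\R^P$ such that $d_p(x,y)=N_p(y-x)$ for all $x,y\in X$. For fixed rational $p$, it can be evaluated to any precision in polynomial time.
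\end{mthm}

The second says that near a vertex, nothing is gained by leaving the complex. Put the vertex at the origin, and let $V\subset P$ be the set of hyperplanes adjacent to it.

\begin{mthm}[Theorem~\ref{thm:retraction}]\label{m:retraction}
For $p\in(1,\infty)$, there is a map $\rho$ from the box $[0,1]^V$ to the star of the origin in $X$ such that $\rho(x)\le x$ coordinatewise, and
\[
d_p(\rho(x),y)\,\le\,N_p(y-x)\qquad\text{for all }x\in[0,1]^V\text{ and }y\in X.
\]
\end{mthm}

The closest precedent that we know for Theorem~\ref{m:retraction} is Wright's contractive retraction of a cube onto a CAT(0) cube complex for the $\ell^1$ metric \cite{Wri}. The construction of $\rho$ is also reminiscent of the Nemhauser--Trotter decomposition for vertex covers \cite{NT}. The optimisation problem that defines $N_p$ is a form of speed scaling with precedence constraints, as studied in scheduling theory \cite{PSU}.

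\subsection{Organisation of the article}

In Section~\ref{sec:norm}, we recall the coordinates on a CAT(0) cube complex and prove the distance formula.

Section~\ref{sec:retraction} contains the proof of Theorem~\ref{m:retraction}, which is illustrated by the examples of Section~\ref{sec:examples}.

In Section~\ref{sec:algorithm}, we combine these results with the ellipsoid method to obtain Theorem~\ref{m:global}.

Section~\ref{sec:trees} concerns tree space. There we prove Theorems~\ref{m:tree} and~\ref{m:socp}.

\section{A norm for the \texorpdfstring{$\ell^p$}{lp} metric}\label{sec:norm}

Throughout the article, $p\in(1,\infty)$. In this section we show that the length metric $d_p$ is the restriction of a norm.

\subsection{Coordinates on CAT(0) cube complexes}

\begin{defi}[Poset with inconsistent pairs]
A \emph{poset with inconsistent pairs} is a finite poset $P$ with a symmetric, irreflexive relation $\#$ such that $a\inc b$ and $b\le c$ together imply $a\inc c$. We write $X_P$ for the set of $x\in[0,1]^P$ that satisfy the following conditions.
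\begin{enumerate}
\item[(X1)] If $a<b$ and $x_b>0$, then $x_a=1$.
\item[(X2)] If $a\inc b$, then $x_ax_b=0$.
\end{enumerate}
\end{defi}

The set $X_P$ is a union of faces of $[0,1]^P$. It is a CAT(0) cube complex whose hyperplanes are indexed by $P$, and every finite CAT(0) cube complex with a chosen vertex has this form, with the chosen vertex at the origin \cite{BC,AOS}.

To move the origin to another vertex $v$, one replaces $x_a$ by $1-x_a$ whenever $v_a=1$. Each condition (X1) or (X2) says that the product of two factors of the form $x_a$ or $1-x_a$ vanishes, so the new relations $<$ and $\#$ can be read off from the old ones, one pair at a time. We call this \emph{rerooting} at $v$.

We fix $X=X_P$ and let $n=|P|\ge1$. For $x,y\in X$, the distance $d_p(x,y)$ is the infimum of the $\ell^p$--lengths of piecewise affine paths in $X$ from $x$ to $y$. We need the following property of this metric, which is classical for $p=2$.

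\begin{thm}[{\cite[\S5.6]{HHP}}]\label{thm:busemann}
The space $(X,d_p)$ is Busemann-convex. In particular, any two points are joined by a unique constant-speed geodesic $\gamma:[0,1]\to X$, and $t\mapsto d_p(\gamma(t),y)$ is convex for every $y\in X$.
\end{thm}

\subsection{Schedules}

To travel from $x$ to $y$, each coordinate must be either raised or lowered, and conditions (X1) and (X2) force some of these moves to be made before others.

\begin{defi}[Jobs and schedules]
For each $a\in P$ there are two \emph{jobs}, $a^+$ and $a^-$. We order the set $P^\pm$ of jobs by
\[
a^+\prec b^+\ \text{ and }\ b^-\prec a^-\quad\text{if }a<b,\qquad\qquad a^-\prec b^+\quad\text{if }a\inc b.
\]
A \emph{schedule} is a function $\tau:P^\pm\to[0,1]$ whose sum over every chain is at most $1$.
\end{defi}

The axiom relating $\#$ to $\le$ makes $\prec$ transitive, and exchanging $+$ and $-$ reverses $\prec$. The schedules form the chain polytope of $P^\pm$, in the sense of \cite{Sta}. We think of $\tau(j)$ as the duration of the job $j$. Decreasing some durations of a schedule gives another schedule.

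For $t,s\ge0$, let $\varphi(t,s)=t^p/s^{p-1}$, with the conventions that $\varphi(0,0)=0$ and $\varphi(t,0)=\infty$ for $t>0$. Since
\[
\varphi(t,s)\,=\,\sup_{u\ge0}\big(pu^{p-1}t-(p-1)u^ps\big),
\]
the function $\varphi$ is convex, lower semicontinuous, and positively homogeneous. It is nondecreasing in $t$ and nonincreasing in $s$, and it satisfies
\begin{equation}\label{eq:subadditive}
\varphi(t+t',s+s')\,\le\,\varphi(t,s)+\varphi(t',s').
\end{equation}

\begin{defi}[Energy]\label{def:norm}
Given $z\in\R^P$, the \emph{lengths} of the jobs are $\ell_z(a^+)=(z_a)_+$ and $\ell_z(a^-)=(-z_a)_+$. The \emph{energy} of a schedule $\tau$ is
\[
\En(z,\tau)\,=\,\sum_{j\in P^\pm}\varphi\big(\ell_z(j),\tau(j)\big).
\]
We define $N_p(z)=\min_\tau\En(z,\tau)^{1/p}$, where the minimum is over all schedules.
\end{defi}

\begin{lem}\label{lem:norm}
The function $N_p$ is a norm on $\R^P$, and $\|z\|_p\le N_p(z)\le\|z\|_1$.
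\end{lem}

\begin{proof}
Durations are at most $1$, which gives the lower bound. For $z\ne0$, the schedule $\tau=\ell_z/\|z\|_1$ has energy $\|z\|_1^p$, which gives the upper bound.

Each $\ell_z(j)$ is convex in $z$, so $\En$ is jointly convex in $(z,\tau)$. The set of schedules is convex, so $N_p^p$ is convex. Hence $\{N_p\le1\}$ is convex. Finally, $N_p$ is positively homogeneous, and it is even because exchanging $+$ and $-$ preserves chains.
\end{proof}

\subsection{The distance formula}

\begin{thm}\label{thm:distance}
For all $x,y\in X$, we have $d_p(x,y)=N_p(y-x)$.
\end{thm}

\begin{proof}
Let $z=y-x$, which we may assume is nonzero. Call a job \emph{active} if it has positive length. Each $a\in P$ has at most one active job, and it has one exactly when $x_a\ne y_a$.

\smallskip
We first show that $d_p(x,y)\le N_p(z)$. Let $\tau$ be an optimal schedule, so that active jobs have positive duration. For each active job $j$, let $s_j$ be the greatest total duration of a chain of active jobs strictly below $j$, and let $e_j=s_j+\tau(j)$. We have $e_j\le1$, and $e_j\le s_k$ whenever $j\prec k$. Define $\gamma:[0,1]\to[0,1]^P$ by moving each coordinate from $x_a$ to $y_a$ at constant speed during the interval $[s_j,e_j]$ of its active job, and keeping it constant at all other times. We claim that $\gamma$ lies in $X$.

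Suppose that $a<b$ and $\gamma_b(t)>0$. If $x_b$ and $y_b$ are both positive, then $\gamma_a$ is constantly $1$. If $x_b=0<y_b$, then $y_a=1$. The job $b^+$ has started by time $t$, so $a^+$ is either inactive or finished, and $\gamma_a(t)=1$. If $y_b=0<x_b$, then $x_a=1$. The job $b^-$ has not finished by time $t$, so $a^-$ is either inactive or has not started, and again $\gamma_a(t)=1$. Thus (X1) holds.

Suppose that $a\inc b$ and that neither $\gamma_a$ nor $\gamma_b$ is identically zero. By (X2) for $x$ and $y$, we may assume that $x_a>0=y_a$ and $x_b=0<y_b$. As $a^-\prec b^+$, the coordinate $\gamma_a$ reaches zero before $\gamma_b$ leaves it. Thus (X2) holds.

By H\"older's inequality,
\[
d_p(x,y)^p\,\le\,\int_0^1\|\gamma'(t)\|_p^p\,dt\,=\,\En(z,\tau)\,=\,N_p(z)^p.
\]

\smallskip
For the reverse inequality, let $\gamma:[0,1]\to X$ be a constant-speed, piecewise affine path from $x$ to $y$, of length $D$. For an active job $j=a^\pm$, let $e_j$ be the first time at which $\gamma_a=y_a$, and let $s_j$ be the last time before $e_j$ at which $\gamma_a=x_a$.

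We claim that if $j\prec k$ are active, then the coordinate of $k$ is constant on $[0,e_j)$. There are three cases.
\begin{itemize}
\item If $j=a^+$ and $k=b^+$ with $a<b$, then $\gamma_a<y_a\le1$ on $[0,e_j)$, so $\gamma_b=0$ there.
\item If $j=b^-$ and $k=a^-$ with $a<b$, then $\gamma_b>y_b\ge0$ on $[0,e_j)$, so $\gamma_a=1$ there.
\item If $j=a^-$ and $k=b^+$ with $a\inc b$, then $\gamma_a>y_a\ge0$ on $[0,e_j)$, so $\gamma_b=0$ there.
\end{itemize}
It follows that $e_j\le s_k$. We therefore obtain a schedule by setting $\tau(j)=e_j-s_j$ for active jobs and $\tau(j)=0$ otherwise. Applying H\"older's inequality to each coordinate on the interval $[s_j,e_j]$ gives
\[
N_p(z)^p\,\le\,\En(z,\tau)\,\le\,\sum_{a\in P}\int_0^1|\gamma_a'(t)|^p\,dt\,=\,D^p.\qedhere
\]
\end{proof}

In particular, $\|x-y\|_\infty\le d_p(x,y)\le n$ for all $x,y\in X$.

\section{Retracting onto the star of a vertex}\label{sec:retraction}

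Let $V$ be the set of minimal elements of $P$. We view $[0,1]^V$ as a face of $[0,1]^P$. The union of the cubes of $X$ that contain the origin is
\[
\St\,=\,X\cap[0,1]^V\,=\,\{x\in[0,1]^V\,:\,x_ax_b=0\text{ whenever }a\inc b\}.
\]
Our aim is to remove the inconsistent pairs from the support of a vector $x\in[0,1]^V$ by lowering coordinates. Lowering $x_b$ takes us further from those points $y$ that have a large $b$--coordinate. However, such a $y$ has $y_a=0$ for all $a\inc b$, so lowering those $x_a$ takes us closer to it. We must choose the amounts so that the gain covers the loss for all $y$ simultaneously.

\subsection{Balanced weights}

\begin{lem}\label{lem:balanced}
Let $\Gamma$ be a finite simple graph without isolated vertices, and let $\mu_a>0$ for each vertex $a$. There are numbers $r_a>0$ for the vertices and $g_{ab}=g_{ba}\ge0$ for the edges such that:
\begin{enumerate}
\item $r_ar_b\ge1$ for every edge $ab$, with equality if $g_{ab}>0$;
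\item $\sum_bg_{ab}=\mu_ar_a$ for every vertex $a$.
\end{enumerate}
\end{lem}

\begin{proof}
Minimise $\sum_a\mu_ae^{\psi_a}$ subject to $\psi_a+\psi_b\ge0$ for every edge $ab$. On a sublevel set, every $\psi_a$ is bounded above. Since every vertex has a neighbour, every $\psi_a$ is then bounded below as well. Hence there is a minimiser $\psi$, and it is unique by strict convexity. The constraints are linear, so there are Lagrange multipliers $g_{ab}\ge0$, vanishing on the constraints that are not tight, with $\mu_ae^{\psi_a}=\sum_bg_{ab}$. Set $r_a=e^{\psi_a}$.
\end{proof}

\begin{rk}
Suppose that $x$ and $y$ lie in cubes that meet only at the origin, that $\Gamma$ is the bipartite graph of inconsistent pairs between their supports, and that the $\mu_a$ are the $p^{\rm th}$ powers of their coordinates. If $\Gamma$ has no isolated vertices, then the level sets of $r$ are the factors $A_j$ and $B_j$ in the distance formula of \cite[\S5.5]{HHP}. As in that paper, $p$ enters only through the passage to $p^{\rm th}$ powers; for $p=2$ this is the squaring map of \cite{MOP}. We do not need this identification. In the next definition, $\Gamma$ comes from a single vector and need not be bipartite.
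\end{rk}

Fix $x\in[0,1]^V$. Let $S$ be the set of $a\in\supp x$ that are inconsistent with some element of $\supp x$, and let $\Gamma$ be the graph on $S$ whose edges are the inconsistent pairs. Apply Lemma~\ref{lem:balanced} with $\mu_a=x_a^p$. Define
\[
\theta_a=\min\big(1,r_a^{2/p}\big)\quad\text{and}\quad w_a=\theta_ax_a\qquad\text{for }a\in S,
\]
and $w_a=0$ for $a\notin S$. We set
\[
\rho(x)\,=\,x-w.
\]
For $b\in S$, let $\theta'_b>0$ be the least value of $\theta_a$ among the neighbours $a$ of $b$ in $\Gamma$.

\begin{lem}\label{lem:matching}
We have $\rho(x)\in\St$ and $0\le\rho(x)\le x$, and $\rho(x)=x$ if $x\in\St$. Moreover, there are numbers $h_{ab}=h_{ba}\ge0$ for the edges of $\Gamma$ such that:
\begin{enumerate}
\item $\sum_bh_{ab}=w_a^p$ for every $a\in S$;
\item if $h_{ab}>0$, then $\theta_a=\theta'_b$.
\end{enumerate}
\end{lem}

\begin{proof}
Every edge of $\Gamma$ has an endpoint $a$ with $r_a\ge1$, and then $\rho(x)_a=0$. Hence $\rho(x)\in\St$. The inequalities hold because $0<\theta_a\le1$, and if $x\in\St$ then $S$ is empty.

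Let $h_{ab}=g_{ab}\min(r_a,r_b)$. When $g_{ab}>0$ we have $r_b=1/r_a$, so
\[
\sum_bh_{ab}\,=\,x_a^p\,r_a\min(r_a,1/r_a)\,=\,x_a^p\min(r_a^2,1)\,=\,w_a^p.
\]
If $h_{ab}>0$ and $c$ is any neighbour of $b$, then $r_c\ge1/r_b=r_a$, and so $\theta_c\ge\theta_a$.
\end{proof}

\subsection{Comparison of distances}

\begin{thm}\label{thm:retraction}
For all $x\in[0,1]^V$ and $y\in X$, we have $d_p(\rho(x),y)\le N_p(y-x)$.
\end{thm}

\begin{proof}
Let $z=y-x$ and $z'=y-\rho(x)=z+w$. Let $\tau$ be an optimal schedule for $z$. By Theorem~\ref{thm:distance}, it suffices to find a schedule $\tau'$ with $\En(z',\tau')\le\En(z,\tau)$.

Every job that has positive length for $z$ or for $z'$ belongs to
\[
J\,=\,\{a^-:a\in\supp x\}\cup\{b^+:b\in\supp y\}.
\]
We may therefore assume that $\tau$ vanishes outside $J$.

Let $A=S\smallsetminus\supp y$ and $B=S\cap\supp y$. For $a\in A$, the job $a^-$ has length $x_a>0$ for $z$, so $\tau(a^-)>0$. The support of $y$ contains no inconsistent pair, so all neighbours in $\Gamma$ of an element $b\in B$ lie in $A$. Set
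\[
s_b\,=\,\max\{\tau(a^-)\,:\,a\text{ is a neighbour of }b\}\,>\,0.
\]
We shorten the jobs of $A$, and give the time that is saved to the jobs of $B$. Precisely, define
\[
\tau'(a^-)=(1-\theta_a)\,\tau(a^-)\quad\text{for }a\in A,\qquad
\tau'(b^+)=\tau(b^+)+\theta'_bs_b\quad\text{for }b\in B,
\]
and let $\tau'$ agree with $\tau$ on all other jobs.

\smallskip
Let us check that $\tau'$ is a schedule. It is enough to consider a chain $C\subset J$. Since $\supp x$ consists of minimal elements of $P$, the chain $C$ contains at most one job of the form $a^-$, and this job comes first. For the same reason, if $C$ contains $b^+$ with $b\in B$, then $b^+$ is the least element of the set $C^+$ of positive jobs of $C$. In particular, there is at most one such $b$. If there is none, then the total duration of $C$ has not increased.

Suppose that there is such a $b$, and let $a_0$ be a neighbour of $b$ with $\tau(a_0^-)=s_b$. Since $a_0^-\prec b^+$, the set $\{a_0^-\}\cup C^+$ is a chain, and hence $s_b+\sum_{j\in C^+}\tau(j)\le1$. If $C$ contains a job $a^-$, then $a$ is a neighbour of $b$, so
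\[
\tau'(a^-)\,=\,(1-\theta_a)\,\tau(a^-)\,\le\,(1-\theta'_b)\,s_b.
\]
Whether or not there is such a job, we obtain
\[
\sum_{j\in C}\tau'(j)\,\le\,(1-\theta'_b)s_b+\theta'_bs_b+\sum_{j\in C^+}\tau(j)\,\le\,1.
\]

\smallskip
It remains to compare the energies. Coordinates outside $S$ make the same contribution to both.

For $a\in A$, the job $a^+$ has length zero for both $z$ and $z'$. The length and the duration of $a^-$ are both multiplied by $1-\theta_a$. By homogeneity of $\varphi$, the energy therefore decreases by
\[
\theta_a\,\varphi\big(x_a,\tau(a^-)\big)\,=\,\frac{w_a^p}{\big(\theta_a\tau(a^-)\big)^{p-1}}.
\]

For $b\in B$, the job $b^-$ keeps its duration and does not get longer. The length of $b^+$ increases by at most $w_b$, and its duration increases by $\theta'_bs_b$. By \eqref{eq:subadditive} and Lemma~\ref{lem:matching}, the energy increases by at most
\[
\frac{w_b^p}{(\theta'_bs_b)^{p-1}}\,=\,\sum_{a}\frac{h_{ab}}{(\theta_as_b)^{p-1}}\,\le\,\sum_{a}\frac{h_{ab}}{\big(\theta_a\tau(a^-)\big)^{p-1}},
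\]
where the sums are over the neighbours $a\in A$ of $b$.

Now sum over $b\in B$. Since $\sum_{b\in B}h_{ab}\le w_a^p$ for each $a\in A$, the total increase is at most the total decrease. Thus $\En(z',\tau')\le\En(z,\tau)$.
\end{proof}

\begin{cor}\label{cor:exact}
Let $y_1,\dots,y_m\in X$, and let $\Phi:\R^m\to\R$ be continuous and nondecreasing in each variable. Then
\[
\min_{x\in\St}\Phi\big(d_p(x,y_1),\dots,d_p(x,y_m)\big)\,=\,\min_{x\in[0,1]^V}\Phi\big(N_p(y_1-x),\dots,N_p(y_m-x)\big),
\]
and $\rho$ sends every minimiser of the right-hand side to a minimiser of the left-hand side.
\end{cor}

\begin{proof}
The two functions agree on $\St$ by Theorem~\ref{thm:distance}. By Theorem~\ref{thm:retraction}, replacing $x$ by $\rho(x)\in\St$ does not increase the second one.
\end{proof}

When $\Phi$ is also convex, the right-hand side is an ordinary convex minimisation problem over a box.

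\section{Examples and counterexamples}\label{sec:examples}

The simplest case of the construction is that of a tree.

\begin{exe}
Let $P=\{1,\dots,k\}$ be an antichain in which all pairs are inconsistent, so that $X$ consists of $k$ edges with a common vertex. Writing $z_+$ and $z_-$ for the positive and negative parts of $z$, we have $N_p(z)=\|z_+\|_p+\|z_-\|_p$. If $x_1\ge\|(x_2,\dots,x_k)\|_p$, then $\rho(x)$ is the point of the first edge with coordinate
\[
x_1-\|(x_2,\dots,x_k)\|_p.
\]
If no coordinate exceeds the $\ell^p$ norm of the others, then $\rho(x)=0$. Thus both $N_p$ and $\rho$ depend on $p$, although the metric of $X$ does not.
\end{exe}

The relaxed problem can have solutions outside $X$, even when the original problem has a unique solution.

\begin{exe}\label{exe:nonunique}
In the previous example, take $k=2$, $y_1=(1,0)$, and $y_2=(0,1)$. For $x=(t,t)$ with $t\in[0,1]$, we have $N_p(y_1-x)=N_p(y_2-x)=1$. All of these points minimise $N_p(y_1-x)^2+N_p(y_2-x)^2$, but only the origin lies in $X$. This is why Theorem~\ref{m:socp} refers to the least solution.
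\end{exe}

For a complex that is not the star of a vertex, our algorithm solves a sequence of convex problems. A positive answer to the following would show that the optimal value is given by just one.

\begin{question}
Given any $x\in[0,1]^P$, is there a point $x'\in X$ with $d_p(x',y)\le N_p(y-x)$ for all $y\in X$?
\end{question}

\section{Minimisation in polynomial time}\label{sec:algorithm}

In this section, $p\in(1,\infty)$ is a fixed rational number. Running times are measured in the Turing model, with rational numbers written in binary. A function is \emph{computable in polynomial time} if its value at a rational point can be found to within $\delta$ in time polynomial in the size of the data defining the function, the size of the point, and $\log\frac1\delta$. We take all error parameters to be less than $1$.

\subsection{Evaluating the norm}

We use the ellipsoid method in the following form.

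\begin{thm}[{\cite[Thm~4.3.13]{GLS}}]\label{thm:ellipsoid}
Let $K\subset\R^d$ be a compact convex set with a polynomial-time membership test, given together with rational $c,r,R$ such that $B(c,r)\subset K\subset B(c,R)$. Let $f:\R^d\to\R$ be convex, computable in polynomial time, and $\Lambda$--Lipschitz on $B(c,2R)$. One can find a rational point $u\in K$ with $f(u)\le\min_Kf+\delta$ in time polynomial in $d$, the size of the data, $\log\Lambda$, and $\log\frac1\delta$.
\end{thm}

The statement in \cite{GLS} produces a point within $\delta'$ of $K$, and compares it with the points whose $\delta'$--neighbourhoods lie in $K$. The form above follows by taking $\delta'$ to be a small multiple of $\delta r/(\Lambda R)$ and applying homotheties centred at $c$.

\begin{lem}\label{lem:evaluate}
The norm $N_p$ is computable in polynomial time.
\end{lem}

\begin{proof}
By homogeneity, we may assume that $\|z\|_1=1$, so that $N_p(z)\le1$. For $\delta\in(0,\frac14)$, let $K$ be the set of schedules in which every duration is at least $\frac\delta{2n}$. Membership in $K$ is decided by computing a longest weighted chain. There are $2n$ jobs, so $K$ contains the ball of radius $\frac1{8n}$ about the constant schedule $\frac1{4n}$.

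If $\tau$ is an optimal schedule, then $(1-\delta)\tau+\frac\delta{2n}$ belongs to $K$. Hence
\[
N_p(z)^p\,\le\,\min_{\tau\in K}\En(z,\tau)\,\le\,(1-\delta)^{1-p}N_p(z)^p.
\]
Replace the function $s\mapsto s^{1-p}$, for $s<\frac\delta{2n}$, by its tangent line at $\frac\delta{2n}$. This extends $\En(z,\cdot)$ from $K$ to a convex function on $\R^{2n}$ with Lipschitz constant at most $p(2n/\delta)^p$. Theorem~\ref{thm:ellipsoid} now gives $N_p(z)^p$ up to an error $O_p(\delta)$, and therefore gives $N_p(z)$ up to an error $O_p(\delta^{1/p})$.
\end{proof}

\subsection{Minimising over a star}

For the rest of the section, let $y_1,\dots,y_m\in X$ be rational points. Let $\Phi:\R^m\to\R$ be convex, nondecreasing in each variable, computable in polynomial time, and $L$--Lipschitz for the supremum norm, where $L\ge1$ is given. We write
\[
F(x)\,=\,\Phi\big(d_p(x,y_1),\dots,d_p(x,y_m)\big).
\]
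This function is $L$--Lipschitz on $X$, and it is convex along geodesics by Theorem~\ref{thm:busemann}. ``Polynomial time'' allows dependence on $n$, the size of the data, $\log L$, and $\log\frac1\eps$.

We do not need to compute $\rho$. It is enough to add a small term that selects a solution lying in $X$.

\begin{pro}\label{pro:star}
A rational point $u\in\St$ with $F(u)\le\min_{\St}F+\eps$ can be found in polynomial time.
\end{pro}

\begin{proof}
Let $\eta=\frac\eps{2n}$, and define $G:\R^V\to\R$ by
\[
G(x)\,=\,\Phi\big(N_p(y_1-x),\dots,N_p(y_m-x)\big)+\eta\|x\|_2^2.
\]
The first term is convex, so $G$ has a unique minimiser $x^\circ$ on $[0,1]^V$, and
\begin{equation}\label{eq:strong}
G(x)\,\ge\,G(x^\circ)+\eta\|x-x^\circ\|_2^2\qquad\text{for all }x\in[0,1]^V.
\end{equation}
By Theorem~\ref{thm:retraction} and the inequalities $0\le\rho(x^\circ)\le x^\circ$, we have $G(\rho(x^\circ))\le G(x^\circ)$. Hence $x^\circ=\rho(x^\circ)\in\St$. The second term of $G$ takes values in $[0,\frac\eps2]$ on the box, so $F(x^\circ)\le\min_{\St}F+\frac\eps2$.

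Let $\delta=\frac\eps{4Ln}$. By Lemmas~\ref{lem:norm} and~\ref{lem:evaluate}, Theorem~\ref{thm:ellipsoid} applies to $G$. It provides a rational $x\in[0,1]^V$ with $G(x)\le G(x^\circ)+\eta\delta^2$. By \eqref{eq:strong}, each coordinate of $x$ is within $\delta$ of the corresponding coordinate of $x^\circ$.

Let $u$ be obtained from $x$ by setting to zero every coordinate that is at most $\delta$. We have $\supp u\subset\supp x^\circ$, so $u\in\St$. Moreover, $d_p(u,x^\circ)\le\|u-x^\circ\|_1\le2\delta n$, and so $F(u)\le F(x^\circ)+\frac\eps2$.
\end{proof}

\subsection{Local-to-global}

\begin{thm}\label{thm:global}
A rational point $x\in X$ with $F(x)\le\min_XF+\eps$ can be found in polynomial time.
\end{thm}

\begin{proof}
Let $x_0$ be the origin. Given $x_k\in X$, round each coordinate to $1$ if it exceeds $\frac12$, and to $0$ otherwise. The result is a vertex $v_k$ of the smallest cube containing $x_k$. Reroot $X$ at $v_k$, and apply Proposition~\ref{pro:star} with error $\frac\eps{8n}$ to obtain a point $x_{k+1}$ in the star of $v_k$.

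Let $x^*$ minimise $F$ on $X$, and write $\Delta_k=F(x_k)-F(x^*)$. Let $\gamma:[0,1]\to X$ be the geodesic from $x_k$ to $x^*$, and let $u=\gamma(\frac1{4n})$. Since $X$ has diameter at most $n$, we have $\|u-x_k\|_\infty\le\frac14$. After rerooting at $v_k$, all coordinates of $x_k$ are at most $\frac12$, so all coordinates of $u$ are less than $1$. By (X1), this means that $u$ lies in the star of $v_k$. Convexity of $F$ along $\gamma$ now gives
\[
\Delta_{k+1}\,\le\,F(u)-F(x^*)+\frac\eps{8n}\,\le\,\Big(1-\frac1{4n}\Big)\Delta_k+\frac\eps{8n}.
\]
As $\Delta_0\le Ln$, we deduce that $\Delta_k\le Ln\,e^{-k/4n}+\frac\eps2$. This is at most $\eps$ once $k\ge4n\log(2Ln/\eps)$.

The input to each step consists of the original data and the vertex $v_k$, so the sizes of the numbers involved do not grow with $k$. The total running time is therefore polynomial.
\end{proof}

Taking $\Phi(t)=\sum_i\lambda_it_i$ gives weighted medians, and taking $\Phi(t)=\max_it_i$ gives smallest enclosing balls. For barycentres, we can also control the position of the minimiser.

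\begin{cor}\label{cor:barycentre}
Let $p=2$, and let $\lambda_1,\dots,\lambda_m$ be positive rational weights summing to $1$. A point of $X$ within distance $\eps$ of the barycentre of the $y_i$ can be found in polynomial time.
\end{cor}

\begin{proof}
Let $\chi:\R\to\R$ be the convex function that is $0$ on $(-\infty,0]$, equals $t^2$ on $[0,n]$, and has slope $2n$ on $[n,\infty)$. Take $\Phi(t)=\sum_i\lambda_i\chi(t_i)$, so that $F(x)=\sum_i\lambda_id_2(x,y_i)^2$ on $X$. In a complete CAT(0) space, the barycentre $x^*$ satisfies $F(x)\ge F(x^*)+d_2(x,x^*)^2$ for all $x$ \cite[Prop.~4.4]{Stu}. Apply Theorem~\ref{thm:global} with error $\eps^2$.
\end{proof}

\section{Tree space}\label{sec:trees}

A \emph{split} of $\{1,\dots,k\}$ is a partition into two nonempty parts. Two splits are \emph{compatible} if some part of one is disjoint from some part of the other. \emph{Tree space} $\Tr_k$ is the set of nonnegative vectors, indexed by the splits, whose supports are pairwise compatible. It is a union of Euclidean orthants, and the induced length metric is complete and CAT(0) \cite{BHV}. The splits in the support of a tree are its \emph{edges}. Pendant edges are compatible with everything, and it makes no difference below whether or not they are recorded.

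\subsection{The Fr\'echet mean}

Let $y_1,\dots,y_m\in\Tr_k$, each given by the list of its edges and their lengths. After rescaling, we may assume that all lengths are at most $1$. Let $V$ be the set of splits that are edges of some $y_i$, which we may assume is nonempty. Regard $V$ as an antichain in which incompatible pairs are inconsistent. The complex $X_V$ is then a subset of $\Tr_k$ containing the $y_i$, and it is equal to the star of its origin.

\begin{lem}\label{lem:restrict}
The inclusion of $(X_V,d_2)$ in $\Tr_k$ is isometric, and the Fr\'echet mean of the $y_i$ lies in $X_V$.
\end{lem}

\begin{proof}
Define $\pi:\Tr_k\to X_V$ by deleting the coordinates outside $V$ and truncating the others at $1$. This map fixes $X_V$ and does not increase the lengths of paths, which proves the first statement. It follows that the image of the mean under $\pi$ is also a minimiser, so the mean is fixed by $\pi$.
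\end{proof}

\begin{thm}\label{thm:socp}
The Fr\'echet mean is the coordinatewise least vector $x$ that appears in an optimal solution of the problem in Theorem~\ref{m:socp}.
\end{thm}

\begin{proof}
Since $V$ is an antichain, the only chains in $V^\pm$ with more than one element are the pairs $a^-\prec b^+$ with $a$ and $b$ incompatible. The constraints therefore say exactly that, for each $i$, the durations $\sigma_{ia}$ for $a^-$ and $\tau_{ia}$ for $a^+$ form a schedule. Minimising \eqref{eq:socp} over these variables leaves $\sum_i\lambda_iN_2(y_i-x)^2$.

By Corollary~\ref{cor:exact} and Lemma~\ref{lem:restrict}, the mean $x^*$ minimises this function on $[0,1]^V$. If $x$ is any other minimiser, then $\rho(x)$ is a Fr\'echet mean, so $x^*=\rho(x)\le x$.
\end{proof}

Each term of \eqref{eq:socp} has the form $t_+^2/s$, so this is a second-order cone program with $O(m|V|)$ variables and $O(m|V|^2)$ constraints.

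\begin{thm}\label{thm:tree_mean}
If the edge lengths and weights are rational, then a tree $T$ within distance $\eps$ of the Fr\'echet mean can be found in time polynomial in the size of the data and $\log\frac1\eps$. Every edge of $T$ of length greater than $\eps$ is an edge of the mean, and these include all edges of the mean of length greater than $2\eps$.
\end{thm}

\begin{proof}
The set $V$ and its incompatible pairs can be listed in polynomial time. Rescaling the trees changes $\log\frac1\eps$ by at most the size of the data. The first statement now follows from Lemma~\ref{lem:restrict} and Corollary~\ref{cor:barycentre}. The second holds because each coordinate is a $1$--Lipschitz function on $\Tr_k$.
\end{proof}

\subsection{Deciding whether an edge is present}

The \emph{sum-of-square-roots problem} asks whether $\sum_{i=1}^m\sqrt{q_i}<Q$, for positive integers $q_i$ and $Q$ written in binary. It goes back at least to \cite{GGJ}, and is not known to be solvable in polynomial time. The following shows that removing the tolerance $\eps$ from the statement about edges in Theorem~\ref{thm:tree_mean} would solve it.

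\begin{pro}\label{pro:sqrt}
The sum-of-square-roots problem reduces in polynomial time to deciding whether a given split is an edge of the Fr\'echet mean of trees with integer edge lengths.
\end{pro}

\begin{proof}
Every power of $2$ is a square or a sum of two squares. Using binary expansions, we can therefore write each $q_i$ as a sum of $s$ squares of nonnegative integers, where $s$ is linear in the size of the input.

Take $k=s+3$. For $1\le j\le s$, let $a_j$ be the split with part $\{1,\dots,j+1\}$, and let $e$ be the split with part $\{1,k\}$. The $a_j$ are pairwise compatible, and each is incompatible with $e$. For $1\le i\le m$, let $y_i$ be a tree in the orthant $O$ spanned by the $a_j$, with integer edge lengths and $\|y_i\|_2^2=q_i$. Let $y_0$ have the single edge $e$, of length $Q$. Give all these trees the same weight.

By Lemma~\ref{lem:restrict}, the mean lies in the union of $O$ and the ray spanned by $e$, which meet only at the origin. At the point $t$ of the ray, the sum of the squared distances is
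\[
f(t)\,=\,(Q-t)^2+\sum_{i=1}^m\big(\sqrt{q_i}+t\big)^2,\qquad\text{and}\qquad f'(0)\,=\,2\Big(\sum_{i=1}^m\sqrt{q_i}-Q\Big).
\]
If $f'(0)\ge0$, then $f(t)>f(0)$ for all $t>0$, so $e$ is not an edge of the mean. If $f'(0)<0$, choose $t>0$ with $f(t)<f(0)$. The geodesic from the point $t$ to any point of $O$ passes through the origin, so by convexity the sum of the squared distances is at least $f(0)$ throughout $O$. In this case, $e$ is an edge of the mean.
\end{proof}

\end{document}
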